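# Anomalous dissipation for the unforced Navier–Stokes equations on $\mathbb R^2\times\mathbb T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth finite-energy initial velocity on $\mathbb R^2\times\mathbb T$ and viscosities $\nu_n\to0$ for which the solutions of the three-dimensional Navier–Stokes equations lose all but an arbitrarily small fraction of their energy in unit time. There is no force and no boundary, and the datum does not depend on the viscosity.

## 1. Introduction

Consider

$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{NS}$$

The *zeroth law of turbulence* asserts that the dissipation $\nu\int_0^1\|\nabla u^\nu\|_2^2\,dt$ need not vanish as $\nu\to0$. This is the physical motivation for Onsager's conjecture and for convex integration in fluids.

Daneri and Székelyhidi [DS, §1.2] recall that vanishing viscosity limits of Leray–Hopf solutions are admissible Euler subsolutions, and they prove an h-principle for subsolutions. Their Mikado flows led to the proof of Onsager's conjecture [I, BDSV]. These results leave open whether any limit of physical solutions of (NS) actually loses energy.

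### Previous results

- Buckmaster and Vicol [BV] obtained Hölder Euler flows as inviscid limits of weak solutions of (NS). Those solutions are not known to be Leray–Hopf.
- Bruè and De Lellis [BD] proved anomalous dissipation with a *viscosity-dependent force*. Refinements include [BCCDS, Ch, Li].
- Without force, Jeong and Yoneda [JY] proved enhanced dissipation, with a lower bound that still tends to zero. In [LYZ] the data depend on $\nu$, and the heat equation already dissipates them.
- Passive scalars dissipate anomalously in suitable prescribed flows [DEIJ, AV] and in certain weak Euler flows [BSW].
- In two dimensions there is no anomaly for measure vorticities with signed singular part [DP]. For a residual set of $L^2$ data there is none for the velocity or for any advected scalar [G].

To our knowledge, no example was known without force and with a fixed, or even $L^2$-convergent, initial datum on a domain without boundary. We give one.

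**Theorem.** *For every $\delta\in(0,1)$ there are a divergence-free $u_0\in C^\infty\cap L^2(\mathbb R^2\times\mathbb T;\mathbb R^3)$ and a sequence $\nu_n\to0$ such that the global solutions of (NS), which are smooth for $t>0$, satisfy*

$$2\nu_n\int_0^1\|\nabla u^{\nu_n}\|_2^2\,dt\ \ge\ (1-\delta)\|u_0\|_2^2>0\qquad\text{for every }n.$$

*The datum has the form $u_0=(v_0,\theta_0)(x_1,x_2)$, with $\theta_0\in C_c^\infty(\mathbb R^2)$ and $\|v_0\|_2\le\delta\|\theta_0\|_2$.*

For such data $u=(v,\theta)$, where $v$ solves the unforced planar Navier–Stokes equations and

$$\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta. \tag{1.1}$$

This solution satisfies the energy equality. It is the only three-dimensional Leray–Hopf solution with this datum, by the weak–strong argument of [BLNNT]. That argument rests on Ladyzhenskaya's inequality on horizontal planes, which gives $|\int (w\cdot\nabla u)\cdot w|\lesssim\|\nabla u\|_{L^2(\mathbb R^2)}\|w\|_2\|\nabla w\|_2$.

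The theorem has two immediate consequences.

1. Every subsolution generated by $u^{\nu_n}$ has generalized energy, in the sense of [DS], at most $\frac\delta2\|u_0\|_2^2$ for a.e. $t\ge1$. So the admissibility inequality can be strict for a true inviscid limit.
2. Fix $v_0$ and $\nu_n$ as in the theorem, with $\delta\le1/2$. Then $(v_0,\theta_0)$ dissipates anomalously for an open dense set of $\theta_0\in L^2(\mathbb R^2)$. Indeed, $\limsup_n(2\nu_n\int_0^1\|\nabla\theta\|_2^2\,dt)^{1/2}$ is a nonzero continuous seminorm of $\theta_0$.

**Scope.** The proof uses the unboundedness of the domain, and $v_0$ is unbounded at spatial infinity. As in [BD], the conclusion holds along a sequence of viscosities. We do not settle the problem on $\mathbb T^3$ or $\mathbb R^3$.

### Idea of the proof

The field $v_0$ consists of tiny, fast vortex dipoles placed far from the origin. They are grouped into *sweeps*. Sweep $j$ crosses the unit disc at time $1-2^{-j}$, and consecutive sweeps are nearly perpendicular. Like Mikado flows, the dipoles occupy disjoint straight tubes, here in space-time.

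A dipole of size $\varepsilon$ and speed $V$ has energy about $\varepsilon^2V^2$ and drags along a strip of fluid of width $\varepsilon$. Covering the disc many times with such strips therefore costs little energy if $V\ll\varepsilon^{-1/2}$.

We cannot locate the strips to precision $\varepsilon$. However, the drift caused by one dipole is a *convex* function of the impact parameter on either side of its path. This forces a large shear at most points. Alternating shears then mix $\theta$ below the viscous scale.

We borrow several ideas:

- the $2\frac12$-dimensional reduction, as in [JY, BD];
- alternating shears, as in [DEIJ];
- Darwin's drift [D];
- travelling dipoles as building blocks [BCK];
- confinement of vortices by rearrangement stability, as in [M];
- Córdoba's second-moment argument for tubes [Co].

Beyond standard parabolic theory, the only external input is the following theorem of Christ, in the form given by Frank and Lieb [FL, Theorem 1]. Write

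$$\mu^c=(\pi\rho^2)^{-1}1_{B(c,\rho)},\qquad I_s(\mu)=\iint_{|x-y|<s}\mu(x)\mu(y)\,dx\,dy.$$

**Rearrangement stability.** *Let $\mu$ be a probability density on $\mathbb R^2$ with $\mu\le(\pi\rho^2)^{-1}$. Then $I_s(\mu)\le I_s(\mu^0)$ for all $s>0$, and*

$$I_s(\mu^0)-I_s(\mu)\gtrsim\inf_c\|\mu-\mu^c\|_1^2\qquad(\rho/2\le s\le\rho). \tag{1.2}$$

## 2. The initial datum

Identify $\mathbb R^2$ with $\mathbb C$, and put $x^\perp=\mathrm ix$ and $K(x)=x^\perp/(2\pi|x|^2)$. We will use

$$\|K*f\|_\infty\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2}. \tag{2.1}$$

Also, if $N\ge2$ points $z$ are $d$-separated and lie at distance $\gtrsim d$ from $x$, then

$$\sum|x-z|^{-2}\lesssim d^{-2}\log N,\qquad \sum|x-z|^{-1}\lesssim d^{-1}\sqrt N. \tag{2.2}$$

### Parameters

Fix a small absolute constant $\gamma>0$. Put $A=10^8/\gamma$, and fix an integer $J\ge10A/\gamma$. Finally choose $\varepsilon_1$ small, and set

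$$\varepsilon_{q+1}=\varepsilon_q^A,\qquad \nu_n=\varepsilon_n^{10^5}.$$

Sweep $j\ge1$ belongs to *block* $q=\lceil j/J\rceil$. With $\varepsilon=\varepsilon_q$, the parameters of this block are

$$V=\varepsilon^{-0.49},\quad p=\varepsilon^{0.3},\quad L=\varepsilon^{-0.01},\quad\rho=\varepsilon^{1000},\quad r=\rho^{1/2},\quad\kappa=\varepsilon^{-20/A},$$

$$\lambda=\varepsilon^{-\gamma},\quad g=\lambda^{-5},\quad M=\lambda^{10},\quad\Lambda=M^{20},\quad\beta=\Lambda^{-10}.$$

A subscript $(j)$ refers to the block of sweep $j$.

Constants in $\lesssim$ and $O(\cdot)$ are absolute. We write $X\lessapprox Y$ if $X\le\lambda^CY$ for an absolute $C$ independent of $\gamma$. Only finitely many such $C$ occur, and we choose $\gamma$ so that $\lambda^C\le\varepsilon^{-0.001}$ for all of them. For $\varepsilon_1$ small, $\lambda$ exceeds $J$, $4^j$, $\kappa^{10}$, $\log(1/\varepsilon)$ and every absolute constant below.

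### The schedule

Sweep $j$ has time and direction

$$t_j=1-2^{-j},\qquad \mathbf e_j=\exp\big(\mathrm i(j\pi/2+2^{-j})\big).$$

When discussing one sweep, we rotate space and shift time so that $\mathbf e_j=1$ and $t_j=0$.

Its dipoles are indexed by pairs of integers $m=(k,l)$, with $0\le k\le k_*=\lfloor\lambda^7\varepsilon^{-0.7}\rfloor$ and $|l|\le1/p$. Their number is $N\simeq\lambda^7/\varepsilon$. Put

$$y_l=lp,\qquad\alpha_k=\beta k/k_*,\qquad s_k=\beta\alpha_k,$$

$$W_m=V(2+y_l)(1+\mathrm i\alpha_k),\qquad z_m(t)=\mathrm iy_l+W_m(t-s_k).$$

The *window* of the sweep is the time interval $[-\beta^2,2\beta^2]$. Different sweeps have disjoint windows. Since $|z_m(t)|\ge V|t-s_k|$, we have $|z_m|\ge10$ outside the window.

**Lemma 1.** *The following hold on the original time interval $[0,1]$.*

*(a) Within one sweep, $|z_m-z_{m'}|\ge2\varepsilon^{0.31}$ for $m\neq m'$, and*

$$\int\sum_{m'\ne m}|z_m-z_{m'}|^{-3}\,dt\lessapprox\varepsilon^{-0.655}.$$

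*(b) Points of sweeps $j<j'$ are at distance $\gtrsim4^{-j}V_{(j)}$ from each other.*

*Proof.* (a) At time $t$, the points with a given $l$ lie on the parabola $x_2=\Pi(x_1,y_l)$, where

$$\Pi(x_1,y)=y+\frac{tx_1}\beta-\frac{x_1^2}{\beta V(2+y)}.$$

Their abscissae are separated by at least $d_0=V\beta^2/k_*\gtrapprox\varepsilon^{0.21}$.

For $|x_1|\le6V$ we have $|\partial_{x_1}\Pi|\lesssim1/\beta$ and $\partial_y\Pi\gtrsim1+x_1^2/V$. Hence the points with index $l'\neq l$ are at distance $\gtrsim|l-l'|\,d_1(t)$ from $z_m$, where

$$d_1(t)=\beta p\big(1+V(t-s_k)^2\big).$$

This proves the separation. Summing along each parabola and then over $l'$ gives

$$\sum_{m'\neq m}|z_m-z_{m'}|^{-3}\lesssim d_0^{-3}+d_1^{-3}+d_0^{-1}d_1^{-2}\lesssim d_0^{-3}+d_1^{-3}.$$

The time integral is $\lessapprox\varepsilon^{-0.63}+p^{-3}V^{-1/2}\lesssim\varepsilon^{-0.655}$.

(b) A point $z$ of sweep $j$ lies within $1+\beta_{(j)}|z|$ of the line $\mathbb R\mathbf e_j$, and likewise for a point $z'$ of sweep $j'$. The two lines make an angle at least $2^{-j-1}$. Since $t_{j'}-t_j\ge2^{-j-1}$, at every time $\max(|z|,|z'|)\gtrsim2^{-j}V_{(j)}$. The claim follows because $\beta_{(j')}\le\beta_{(j)}\ll2^{-j}$. ∎

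### The dipoles

Let $e_m=W_m/|W_m|$ and $\Gamma_m=4\pi\varepsilon|W_m|\simeq\varepsilon^{0.51}$. At the original time $0$, place vortices of circulations $\pm\Gamma_m$ at $z_m\pm\mathrm i\varepsilon e_m$. The profile of each vortex is $\mu^0$, mollified radially at scale $\rho^{10}$.

Let $\omega_{0,j}$ be the vorticity of sweep $j$. It has integral zero, so

$$\|K*\omega_{0,j}\|_2^2=-\frac1{2\pi}\iint\log|x-y|\,\omega_{0,j}(x)\omega_{0,j}(y)\,dx\,dy.$$

Each dipole contributes $O(\varepsilon^{1.02}\log(1/\varepsilon))$. Each pair of distinct dipoles contributes $O(\varepsilon^{3.02}\varepsilon^{-0.62})$. The total is $\lessapprox\varepsilon^{0.02}$. Therefore the series

$$v_0=\sum_jK*\omega_{0,j}$$

converges in $L^2$, and $\|v_0\|_2\le J\sum_q\varepsilon_q^{0.009}\to0$ as $\varepsilon_1\to0$. The vorticity is a locally finite sum of smooth functions, so $v_0$ is smooth.

Fix a nonzero $\chi\in C_c^\infty(B(0,1/4);[0,1])$ and set

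$$\theta_0(x)=\chi(x)\sin(k_0\,\mathbf e_1\cdot x),\qquad k_0=\varepsilon_1^{-4}.$$

Then $\|\theta_0\|_2\gtrsim1$. We shall prove that for every $n$,

$$\|\theta^{\nu_n}(1)\|_2^2\lesssim\delta_*:=\varepsilon_1^{0.4}+\sum_j\lambda_{(j)}^{-1}. \tag{2.3}$$

We have $\delta_*\to0$ as $\varepsilon_1\to0$, and $\|v(1)\|_2\le\|v_0\|_2$. So the theorem follows from (2.3) and the energy equality.

## 3. The dipoles follow the schedule

From now on fix $n$ and $\nu=\nu_n$. Call the blocks $q\le n$ *live*. For a live block, $\nu\le\rho^{100}$. We write $O(\nu^\infty)$ for quantities bounded by $C\exp(-\nu^{-1/4})$.

At fixed $\nu$, the pair $(v,\theta)$ depends continuously in $C_tL^2$ on $v_0\in L^2$. For $\theta$ this follows from the energy estimate and $|\theta|\le1$. It therefore suffices to prove (2.3) when $v_0$ is truncated after a block $n'\ge n$, with bounds independent of $n'$. We make this truncation, so that $v$ is smooth and bounded.

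We have

$$\|v(t)\|_\infty\lesssim(\nu t)^{-1/2},\qquad\text{and}\qquad\|\nabla^2v(t)\|_\infty\lesssim\nu^{-5}\ \text{ for }t\ge\nu. \tag{3.1}$$

Indeed, monotonicity of the enstrophy and $\|v_0\|_2\le1$ give $\|\omega(t)\|_2^2\le(2\nu t)^{-1}$. Nash's estimate for divergence-free drifts then gives $\|\omega(t)\|_\infty\lesssim(\nu t)^{-1}$. Now use $\|v\|_\infty^2\lesssim\|v\|_2\|\omega\|_\infty$. The second bound is the standard smoothing estimate for bounded mild solutions, applied on a time interval of length $\simeq\nu^3$.

Write $\omega=\sum_i\Gamma_i\mu_i$, where $i$ runs over the individual vortices and each probability density $\mu_i$ solves (1.1). Then $\mu_i\le(\pi\rho^2)^{-1}$. Moreover, $\mu_i(t)$ is the law of the *path*

$$X(t)=X(0)+\int_0^tv(X(s),s)\,ds+\xi(t), \tag{3.2}$$

where $X(0)$ has law $\mu_i(0)$ and $\xi$ is $\sqrt{2\nu}$ times a Brownian motion. A continuous $\xi$, and any path driven by it, is *tame* up to time $t$ if $|\xi|\le\nu^{1/4}$ on $[0,t]$. Tameness fails with probability $\lesssim\exp(-c/(t\sqrt\nu))$.

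Let $a_i=\int x\mu_i$ be the centre of vortex $i$. For a dipole with centres $a_\pm$, put

$$Z_m=\tfrac12(a_++a_-),\qquad d_m=a_+-a_-,\qquad U_m=-\frac{\mathrm i\Gamma_m}{2\pi\overline{d_m}}.$$

Initially $Z_m=z_m$ and $U_m=W_m$.

**Proposition 2.** *On $[0,1]$, in every live block:*

- **(H1)** $|Z_m-z_m|\le\varepsilon^{0.35}$ *and* $|U_m-W_m|\le\lambda$.
- **(H2)** *Every path that starts in $\operatorname{supp}\mu_i(0)$ and is tame up to time $t$ satisfies $|X(t)-a_i(t)|\le r$.*

*Moreover, there is a real $w_m(t)=O(\kappa/V)$ such that*

$$|Z_m-z_m|\lesssim\varepsilon^{0.36},\qquad\dot Z_m=(1+w_m)W_m+O(\varepsilon^{0.36}). \tag{3.3}$$

*Proof.* We assume (H1) and (H2) on $[0,T]$ for all live blocks, and improve each bound by a factor of at least two. This suffices by continuity, since $v$ is bounded and $\nu^{1/4}\ll r$. By (H1), Lemma 1 holds for the actual positions $Z_m$, with separation $\varepsilon^{0.31}$.

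**Step 1: decomposition of the velocity.**

For a live vortex, let $\tilde\mu_i$ be $\mu_i$ times a smooth cutoff equal to $1$ on $B(a_i,2r)$ and supported in $B(a_i,3r)$. Put $h_i=\Gamma_iK*\tilde\mu_i$. By (H2), (3.1) and Gaussian tails,

$$\int_{|x-a_i|>r}(1+|x-a_i|+|v|)\,\mu_i=O(\nu^\infty),\qquad \Gamma_iK*\mu_i=h_i+O(\nu^\infty).$$

The second estimate uses (2.1). At distance $d\ge10\varepsilon$ from a dipole, its field $h_++h_-$ has $k$-th derivatives $O(\varepsilon^{1.51}d^{-2-k})+O(\nu^\infty)$ for $k\le2$. In particular, at distance at least $1$ from all its dipoles, a live sweep generates a field of $C^2$ size $\lessapprox\varepsilon^{0.51}$.

Next consider a block that is not live. Its vortices start at distance at least $V/3\gg\nu^{-1}$ from the origin. By (3.1), their paths move by at most $C\nu^{-1/2}+|\xi|$. So the mass of $\mu_i$ outside $B(a_i(0),V/100)$ is at most $e^{-V}$. By (2.1), all these outer parts together generate a field $O(\nu^\infty)$.

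On $|x|\le\nu^{-1}$, the inner part generates a harmonic field equal to $\Gamma_iK(x-a_i(0))+O(|\Gamma_i|\nu^{-1/2}V^{-2})$ in $C^2$. The leading terms of the two vortices of a dipole cancel to the same accuracy. The inner parts of the whole block thus contribute $\lessapprox\varepsilon^{0.49}\nu^{-1/2}\le\varepsilon^{0.48}$.

Consequently, let $q\le n$, and let $|x|\le\nu^{-1}$ be at distance at least $1$ from the live dipoles of blocks $>q$. Then

$$v=\sum_{i\text{ in blocks}\,\le q}h_i+h_{>q}+O(\nu^\infty),\qquad\|h_{>q}\|_{C^2}\le\varepsilon_{q+1}^{0.4}\le\rho_q^{11}. \tag{3.4}$$

We also need time derivatives. On $B(a_i,3r)$, the field of all the other vortices is at most $\varepsilon^{-1}$. In the self-interaction we symmetrize, using $|K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))|\lesssim\|\nabla^2\phi\|_\infty$. For smooth $\phi$ this gives

$$\Big|\frac d{dt}\int\phi\,\tilde\mu_i\Big|\lesssim\varepsilon^{-1}\|\nabla\phi\|_{C^1}+O(\nu^\infty)\|\phi\|_{C^0}, \tag{3.5}$$

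with norms taken on $B(a_i,3r)$.

For block $q$, define the *background* $b=\sum_{i\text{ in blocks}<q}h_i$. It vanishes if $q=1$. Otherwise it involves at most $\varepsilon_{q-1}^{-2}$ vortices, all in $B(0,\varepsilon_{q-1}^{-1})$, and $\kappa=\varepsilon_{q-1}^{-20}$. So for $|x|\le\nu^{-1}$ at distance at least $1$ from them, and for $k\le3$,

$$|\nabla^kb|\le\kappa(1+|x|)^{-1-k},\qquad|\nabla^k\partial_tb|\le\kappa(1+|x|)^{-2}. \tag{3.6}$$

**Step 2: confinement.**

Fix a live vortex, in block $q$, and drop its index. Let $\varphi=\frac1{2\pi}\log|\cdot|*\mu$. Let $\psi$ be the sum of $\frac{\Gamma_{i'}}{2\pi}\log|\cdot|*\tilde\mu_{i'}$ over the other vortices of blocks $\le q$. On $B(a,10r)$ the function $\psi$ is harmonic, and (3.4) and (3.5) give

$$v=\nabla^\perp(\Gamma\varphi+\psi)+O(\rho^{10}),\qquad\|\psi\|_{C^3}+\|\partial_t\psi\|_{C^3}\le\varepsilon^{-10}.$$

Put $\mathcal E(\mu)=-\frac12\int\varphi\mu$, and define the energy deficit

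$$\mathcal D=\mathcal E(\mu^0)-\mathcal E(\mu)=\frac1{4\pi}\int_0^\infty\big(I_s(\mu^0)-I_s(\mu)\big)\frac{ds}s\ \ge0.$$

Since $|\nabla\varphi|\lesssim\rho^{-1}$, initially $\mathcal D\lesssim\rho^9$. As long as $\mathcal D$ is below a small constant, there is a point $c=c(t)$ with

$$\|\mu-\mu^c\|_1\lesssim\mathcal D^{1/2},\qquad\mu(\{|x-c|>4\rho\})\lesssim\mathcal D. \tag{3.7}$$

The first bound follows from (1.2). For the second, take $2\rho\le s\le3\rho$. Then $I_s(\mu^0)=1$, while $1-I_s(\mu)\ge\mu(B(c,\rho))\,\mu(\{|x-c|>4\rho\})$.

It follows that $|a-c|\le2r$, and then that $|a-c|\lesssim\rho\mathcal D^{1/2}+r\mathcal D+O(\nu^\infty)$.

For $h$ harmonic on $B(a,10r)$ with $\|h\|_{C^2}\le\varepsilon^{-10}$, write $[h]=\int h\tilde\mu-h(a)$. Subtract from $h$ its affine Taylor polynomial at $c$. The remainder is $O(\varepsilon^{-10}|x-c|^2)$ and has integral zero against $\mu^c$. Hence

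$$|[h]|\lesssim\varepsilon^{-10}(\rho^2\mathcal D^{1/2}+r^2\mathcal D)+O(\nu^\infty). \tag{3.8}$$

The self-interaction does not move the centre, so

$$\dot a=\nabla^\perp\psi(a)+[\nabla^\perp\psi]+O(\rho^{10}).$$

Furthermore,

$$\begin{aligned}\frac d{dt}\Big(\Gamma\mathcal E-\int\psi\tilde\mu\Big)&=-\int v\cdot\nabla(\Gamma\varphi+\psi)\,\tilde\mu-\nu\Gamma\|\mu\|_2^2-\int\partial_t\psi\,\tilde\mu+O(\nu^\infty)\\&=-\int\partial_t\psi\,\tilde\mu+O(\rho^9).\end{aligned}$$

Adding $\frac d{dt}\psi(a(t),t)$ gives

$$\frac d{dt}\big(\Gamma\mathcal E-[\psi]\big)=-[\partial_t\psi]+\nabla\psi(a)\cdot[\nabla^\perp\psi]+O(\rho^9).$$

Integrate in time, and use (3.8) and $|\Gamma|\ge\varepsilon$. The running supremum $\mathcal D_*$ of $\mathcal D$ satisfies

$$\mathcal D_*\lesssim\varepsilon^{-21}(\rho^2\mathcal D_*^{1/2}+\rho\mathcal D_*)+\rho^8.$$

Thus $\mathcal D_*\le\rho^{3.9}$, on all of $[0,T]$ by continuity. In particular,

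$$\dot a=\nabla^\perp\psi(a)+O(\rho). \tag{3.9}$$

Now let $r/10\le|x-a|\le r$. We have $K*\mu^c(x)=K(x-c)$. Split $\mu-\mu^c$ into its parts inside and outside $B(c,4\rho)$. By (3.7) and (2.1),

$$|K*\mu(x)-K(x-a)|\lesssim\frac{\mathcal D^{1/2}}r+\frac{\mathcal D^{1/2}}\rho+\frac{|a-c|}{r^2}\lesssim\rho^{0.9}.$$

For a tame path put $z=X-\xi-a$. While $r/8\le|z|\le r/4$, we obtain $\dot z=\nabla^\perp\Theta(z,t)+O(\rho^{0.9})$, where

$$\Theta(z,t)=\frac\Gamma{2\pi}\log|z|+\psi(a+z,t)-\psi(a,t)-z\cdot\nabla\psi(a,t).$$

Hence

$$\Big|\frac d{dt}\Theta(z(t),t)\Big|\lesssim\rho^{0.9}/r+\varepsilon^{-20}r^2\lesssim\rho^{0.4}.$$

Crossing this annulus would change $\Theta$ by $\gtrsim|\Gamma|\ge\varepsilon$, which is impossible in unit time. So (H2) holds with $r/2$ in place of $r$.

**Step 3: motion of a dipole.**

Fix a live dipole, in block $q$, and drop its index. Let $f=\bar b$, and let $f_1$ be the complex conjugate of the field of the other dipoles of block $q$. Both are holomorphic near the segment $[a_-,a_+]$.

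Take suprema over this segment. Lemma 1 and (2.2) give

$$\sup|f_1|\le\varepsilon^{0.88},\qquad V\int\sup|f_1'|\,dt\lessapprox\varepsilon^{-0.49+1.51-0.655}=\varepsilon^{0.365}. \tag{3.10}$$

Here the other sweeps of the block contribute only $\lessapprox\varepsilon^{0.51}V^{-2}$ to $f_1$ and $f_1'$.

In (3.9), replace the partner vortex by a point vortex. This gives

$$\dot Z=U+\overline{f(Z)}+O(\varepsilon^{0.88}),\qquad\overline{\dot d}=(f+f_1)(a_+)-(f+f_1)(a_-)+O(\varepsilon^{400}).$$

Put $\sigma=U/\bar U=-d/\bar d$. Then

$$\dot U=\sigma U\big(f'(Z)+O(\kappa\varepsilon+\sup|f_1'|)\big).$$

The main term is almost a total derivative. Using $|\dot\sigma|\lesssim|\dot U|/V$ and (3.6), we find

$$\Big|\frac d{dt}\big(U-\sigma f(Z,t)\big)\Big|\lesssim\frac{\kappa^2}{(1+|Z|)^2}+V\big(\kappa\varepsilon+\sup|f_1'|\big).$$

By (H1) and (3.10), the right side has time integral $O(\varepsilon^{0.36})$. Initially $|f(Z)|\lesssim\kappa/V$. Since $\sigma=e^2+O(\lambda/V)$ with $e=W/|W|$, we conclude that

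$$U=W+e^2f(Z)+O(\varepsilon^{0.36}),\qquad\dot Z=W+2e\operatorname{Re}\big(ef(Z)\big)+O(\varepsilon^{0.36}).$$

Finally, $\int|f(Z)|\,dt\lesssim\kappa V^{-1}\log V$. This proves (3.3) and $|U-W|\lesssim\kappa$, which improve (H1). ∎

Let $v_m$ be the field of the two point vortices $\pm\Gamma_m$ at $a_\pm$. By (H1),

$$\overline{v_m(x)}=\frac{4\varepsilon^2W_m(1+O(\lambda/V))}{(x-Z_m)^2-d_m^2/4},\qquad d_m=2\mathrm i\varepsilon e_m(1+O(\lambda/V)), \tag{3.11}$$

where the error factors depend only on time.

**Corollary 3.** *At times in $[\nu,1]$ outside the windows of live sweeps, $\|v\|_{C^1(B(0,1))}\le\varepsilon_1^{0.4}$.*

*During the window of a live sweep, at points of $B(0,2)$ at distance at least $\varepsilon^2$ from the vortex centres,*

$$v=b+\sum_mv_m+O(\varepsilon^{1.4})\quad\text{in }C^1, \tag{3.12}$$

*where the sum is over that sweep. The bounds (3.6) hold on $B(0,2)$ during the window.*

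*Proof.* The $O(\nu^\infty)$ term in (3.4) is also negligible in $C^1$, by interpolation with the second bound in (3.1). The first claim then follows from Step 1.

For the second claim, the other sweeps of the same block are at distance $\gtrapprox V$, and they contribute $\lessapprox\varepsilon^{0.51}V^{-2}=\varepsilon^{1.49}$. Replacing the cores by points costs $O(Nr\varepsilon^{-6})$. ∎

## 4. A sweep acts as a strong shear

Fix a live sweep $j$ and a noise $\xi$ that is tame up to time $1$. Let $F$ be the flow map of (3.2) across the window. It is an area-preserving diffeomorphism.

Call a point $x$ *regular* if there is a real $S$ with $\lambda\le|S|\le M^3$ such that

$$|F(x')-x'|\le\beta,\qquad|DF(x')-S\,\mathbf e_j\otimes\mathbf e_j^\perp|\le2\qquad\text{for all }x'\in B(x,\varepsilon^2). \tag{4.1}$$

Here we use the operator norm. The regular points form a closed set.

**Proposition 4.** *The non-regular points of $B(0,0.4)$ have measure $O(1/\lambda)$.*

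The proof occupies this section. We work in the frame of the sweep.

### 4.1 Most particles have a close encounter

Let $\Phi_t$ be the flow of $b$ from the start of the window. By (3.6), during the window and on $B(0,1.9)$,

$$\|\Phi_t^{\pm1}-\mathrm{id}\|_{C^2}\lesssim\kappa\beta^2,\qquad|\partial_tD\Phi_t^{-1}|\lesssim\kappa.$$

By (3.3), the curve $t\mapsto\Phi_t^{-1}(Z_m(t))$ crosses the strip $|x_1|\le1/2$ as a graph $x_2=G_m(x_1)$, with $G_m=y_l+O(\beta)$.

For $x$ in $Q=[-\frac12,\frac12]^2$, define the impact parameters

$$\eta_m(x)=\frac{x_2-G_m(x_1)}\varepsilon.$$

Call $x$ *typical* if

$$\sum_m\frac1{1+|\eta_m|}\le M,\qquad\#\{m:|\eta_m|\le2g\}\le\lambda^3,\qquad\min_m|\eta_m|\le g. \tag{4.2}$$

**Lemma 5.** *The non-typical points of $Q$ have measure $O(1/\lambda)$.*

*Proof.* The first two quantities in (4.2) have integrals $\lesssim N\varepsilon\log(1/\varepsilon)\lesssim\lambda^8$ and $\lesssim Ng\varepsilon\lesssim\lambda^2$. Markov's inequality handles both.

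For the third condition, we estimate the intersections of the tubes $T_m=\{x\in Q:|\eta_m|\le g\}$.

The graph of $G_m$ has tangent $D\Phi_t^{-1}(Z_m)(\dot Z_m-b)$. So by (3.3),

$$G_m'=\Sigma(\alpha_k,y_l,Z_m,t)+O(\varepsilon^{0.85}),$$

where $\Sigma(\alpha,y,Z,t)$ is the slope of the vector

$$D\Phi_t^{-1}(Z)\Big(1+\mathrm i\alpha-\frac{b(Z,t)}{V(2+y)}\Big).$$

Its derivatives satisfy

$$\partial_\alpha\Sigma=1+O(\kappa\beta^2),\qquad|\partial_y\Sigma|\lesssim\kappa/V,\qquad|\nabla_Z\Sigma|\lesssim\kappa\beta^2,\qquad|\partial_t\Sigma|\lesssim\kappa.$$

Take $m=(k,l)$ and $m'=(k',l')$, and put $G=G_m-G_{m'}$ and $\Delta=\alpha_k-\alpha_{k'}$. Let $t,t'$ be the times at which the two curves reach a given abscissa, and let $Z=Z_m(t)$ and $Z'=Z_{m'}(t')$. From the definitions and (3.3),

$$\begin{aligned}|Z-Z'|&\lesssim|G|+\kappa|t-t'|,\\|y_l-y_{l'}+\Delta\operatorname{Re}Z|&\lesssim|Z-Z'|+\varepsilon^{0.36},\\|t-t'|&\lesssim\beta|\Delta|+V^{-1}\big(|Z-Z'|+|y_l-y_{l'}|+\varepsilon^{0.36}\big).\end{aligned}$$

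These imply $|t-t'|\lesssim\beta|\Delta|+|G|/V+\varepsilon^{0.85}$. Therefore

$$G'=\Delta+O\big(\kappa\beta(|\Delta|+|G|)+\kappa\varepsilon^{0.85}\big), \tag{4.3}$$

$$y_l-y_{l'}=-\Delta\operatorname{Re}Z+O\big(|G|+\kappa\beta|\Delta|+\varepsilon^{0.36}\big). \tag{4.4}$$

Suppose the two tubes meet, so that $|G|\le2g\varepsilon$ somewhere. If $k=k'$, then (4.4) forces $l=l'$, since $\varepsilon^{0.36}\ll p$.

If $k\ne k'$, then $|\Delta|\ge\varepsilon^{0.71}$. Gronwall's inequality in (4.3) gives $|G|\lesssim|\Delta|$, and so $G'=\Delta(1+O(\sqrt\beta))$ throughout. Thus

$$|T_m\cap T_{m'}|\le\int(2g\varepsilon-|G|)_+\,dx_1\le(1+C\sqrt\beta)\frac{(2g\varepsilon)^2}{|\Delta|}.$$

Since $|\operatorname{Re}Z|\le\frac12+C\kappa\beta^2$, (4.4) allows at most $(1+C\sqrt\beta)|\Delta|/p+C$ values of $l'$ for given $k,l,k'$.

For each $k$, there are $(1+O(\beta))/p$ nonempty tubes, and all but $O(\beta/p)$ of them have area exactly $2g\varepsilon$. Put

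$$\mathfrak n=\sum_m1_{T_m},\qquad\bar{\mathfrak n}=\frac{2g\varepsilon(k_*+1)}p\simeq\lambda^2.$$

Then $\int_Q\mathfrak n=(1+O(\beta))\bar{\mathfrak n}$, and

$$\int_Q\mathfrak n^2\le C\bar{\mathfrak n}+\Big(\frac{2g\varepsilon}p\Big)^2\sum_{k\ne k'}\Big(1+C\sqrt\beta+\frac{Cp}{|\alpha_k-\alpha_{k'}|}\Big)\le C\bar{\mathfrak n}+(1+C\sqrt\beta)\bar{\mathfrak n}^2.$$

The last step uses $p\beta^{-1}\log k_*\le\sqrt\beta$. By Cauchy–Schwarz,

$$|\{\mathfrak n>0\}|\ge\frac{(\int\mathfrak n)^2}{\int\mathfrak n^2}\ge1-C\lambda^{-2}.\qquad∎$$

### 4.2 The drift caused by one dipole

In the frame of a dipole with unit speed and vortices at $\pm\mathrm i$, particles obey

$$\overline{d\zeta/ds}=\frac4{\zeta^2+1}-1. \tag{4.5}$$

**Lemma 6.** *There is a smooth even function $D$ on $\mathbb R\setminus\{0\}$ with $D\ge0$ and $D''\ge0$, such that*

$$D\lesssim\log\frac2{|\eta|},\qquad|D'|\lesssim\frac1{|\eta|},\qquad D''\simeq\frac1{\eta^2}\qquad(|\eta|\le1),$$

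*and $D+|D'|+D''\lesssim|\eta|^{-3}$ for $|\eta|\ge1$.*

*On the set $|\operatorname{Re}\zeta-L|\le L/2$, $\ 1/(4M)\le|\operatorname{Im}\zeta|\le2\Lambda$, the time-$2L$ map of (4.5) is*

$$\zeta\mapsto\zeta-2L+D(\operatorname{Im}\zeta)+O(M^C/L)\quad\text{in }C^1. \tag{4.6}$$

*Along the way, $|\zeta(s)+s-\zeta(0)|\lesssim\log M$. Both statements persist under a time-dependent perturbation of (4.5) that is $O(\varepsilon^{0.4})$ in $C^1$ on a small fixed neighbourhood of the trajectory.*

*Proof.* By symmetry we may work in the upper half-plane. The complex potential

$$w(\zeta)=\zeta+2\mathrm i\log\frac{\zeta-\mathrm i}{\zeta+\mathrm i}=\zeta+O(1/\zeta),\qquad w'(\zeta)=\frac{\zeta^2-3}{\zeta^2+1},$$

turns (4.5) into $dw/ds=-|w'|^2$.

The separatrices joining $\pm\sqrt3$ bound Kelvin's oval, which contains the segment $[-\mathrm i,\mathrm i]$. Consider the part of the upper half-plane outside the oval. On its boundary $w$ is real and monotone, so $w$ maps it conformally onto the upper half-plane. Let $\zeta(w)$ be the inverse map, and put

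$$H(w)=\zeta'(w)-1=\frac4{\zeta^2-3}.$$

At infinity, $H=O(|w|^{-2})$ and $H'=O(|w|^{-3})$. Near the two boundary points $w_\pm=w(\pm\sqrt3)$,

$$|H|\simeq|w-w_\pm|^{-1/2},\qquad|H'|\simeq|w-w_\pm|^{-3/2}.$$

Elsewhere both are bounded. For $\eta>0$ define

$$D(\eta)=\int_{\mathbb R}\big(|\zeta'(\phi+\mathrm i\eta)|^2-1\big)\,d\phi=\int_{\mathbb R}|H(\phi+\mathrm i\eta)|^2\,d\phi.$$

The two integrals agree because $\int H\,d\phi=0$ by Cauchy's theorem. The Laplacian of $|H|^2$ is $4|H'|^2$, so

$$D''(\eta)=4\int_{\mathbb R}|H'(\phi+\mathrm i\eta)|^2\,d\phi.$$

All the bounds on $D$ follow.

For $w=\phi+\mathrm i\eta$, put

$$\tau=\phi+\int_{-\infty}^\phi\big(|\zeta'(\phi'+\mathrm i\eta)|^2-1\big)\,d\phi'.$$

The flow preserves $\eta$, and $d\tau/ds=-1$. With errors measured in $C^1$, we have $\tau+\mathrm i\eta=\zeta+O(1/L)$ where $\operatorname{Re}\zeta\le-L/4$. Likewise $\tau-D(\eta)+\mathrm i\eta=\zeta+O(1/L)$ where $\operatorname{Re}\zeta\ge L/4$. This gives (4.6).

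These trajectories stay outside the oval, hence a fixed distance from $\pm\mathrm i$. They satisfy

$$\int(1+|\zeta|)^{-2}\,ds\lesssim1+D(\eta)\lesssim\log M.$$

This bounds the displacement. It also bounds the Gronwall factors for the equation and its linearization by $M^C$. So the perturbation changes the flow by $O(M^CL\varepsilon^{0.4})$ in $C^1$. ∎

In particular, for $|\eta|\ge1/(4M)$,

$$D+|D'|\lesssim\frac M{1+|\eta|},\qquad D''\lesssim\frac{M^2}{1+|\eta|}. \tag{4.7}$$

### 4.3 Composing the encounters

Fix a typical $x$. Let $\mathcal N=\{m:|\eta_m(x)|\le\Lambda\}$, so that $\#\mathcal N\lesssim M\Lambda$. Define

$$S(\sigma)=\sum_{m\in\mathcal N}D'(\eta_m+\sigma).$$

**Lemma 7.** *Let $Y^0\in\mathbb R^2$ satisfy $|Y^0|\le1$ and $|\eta_m+Y_2^0|\ge1/M$ for all $m$. Then $x'=x+\varepsilon Y^0$ satisfies $|F(x')-x'|\le\beta$, and*

$$DF(x')=\begin{pmatrix}1&S(Y_2^0)\\0&1\end{pmatrix}+O(M^{-10}).$$

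*Proof.* Let $c(t)=\Phi_t(x)$, and let $t_m$ be the time at which the $m$-th curve has abscissa $x_1$. Then

$$c(t_m)-Z_m(t_m)=\mathrm i\varepsilon\eta_m(1+O(\beta)),\qquad\dot Z_m-\dot c=W_m+O(\kappa).$$

Hence $|c-Z_m|\simeq\varepsilon|\eta_m|+V|t-t_m|$ throughout the window.

For $m\in\mathcal N$, define the *encounter* $E_m=\{t:|t-t_m|\le L\varepsilon/|W_m|\}$. It lies in the window. During $E_m$ we have $|c-Z_m|\lesssim\varepsilon^{0.99}$. The dipoles are $\varepsilon^{0.31}$-separated, so the encounters are disjoint.

Write the path from $x'$ as $c+\varepsilon Y$ plus the noise increment since the start of the window. The shift by the noise is absorbed in the error of (3.12). For $|Y|\le\sqrt\Lambda$ we get

$$\dot Y=\sum_{m\in\mathcal N}1_{E_m}(t)\,\varepsilon^{-1}v_m(c+\varepsilon Y)+R(Y,t).$$

The remainder $R$ consists of:

- the term $\varepsilon^{-1}(b(c+\varepsilon Y)-b(c))$;
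- an error of $C^1$ size $O(\varepsilon^{0.4})$;
- the terms $\varepsilon^{-1}v_m(c+\varepsilon Y)$ of the dipoles not currently in an encounter.

The dipoles in the last group satisfy $|c-Z_m|\gtrsim\Lambda\varepsilon$.

*The remainder.* During an encounter, (2.2) gives $\|R\|_{C^1}\le\varepsilon^{-0.12}$ away from the vortex centres. The same bound holds for the dipole part of $R$ on the whole disc $|Y|\le\sqrt\Lambda$.

Let $\mathcal O$ be the window with the encounters removed. We claim that

$$\int_{\mathcal O}\|\nabla_YR\|_\infty\,dt\lesssim\frac M\Lambda,\qquad\sup_t\Big|\int_{\mathcal O\cap(-\infty,t]}R(0,t')\,dt'\Big|\lesssim\frac1\Lambda. \tag{4.8}$$

Since $|\nabla v_m|\lesssim\varepsilon^2V|c-Z_m|^{-3}$, the first integral is

$$\lesssim\kappa\beta^2+\varepsilon^{0.4}+\sum_{m\notin\mathcal N}\eta_m^{-2}+\frac{\#\mathcal N}{L^2}\lesssim\frac M\Lambda.$$

For the second bound, (3.11) gives, for each dipole outside its own encounter,

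$$\varepsilon^{-1}\overline{v_m(c)}=\frac d{dt}\frac{4\varepsilon}{c-Z_m}+O\Big(\frac{\varepsilon V}{\Lambda^2|c-Z_m|^2}\Big).$$

Integrate up to time $t$, omitting $E_m$ if $m\in\mathcal N$, and sum over $m$.

- The error terms contribute $O(M/\Lambda^2)$.
- The endpoints of the encounters contribute $O(\#\mathcal N/L)$.
- At each of the two outer endpoints, at most one dipole is within $\varepsilon^{0.31}/2$ of $c$, and it contributes $O(1/\Lambda)$. By (2.2), the others contribute $O(\varepsilon^{0.69}\sqrt N)\lessapprox\varepsilon^{0.19}$.

Removing the encounters of the other dipoles from the domain of integration changes the total by $O(\varepsilon\,\#\mathcal N)$. This proves (4.8).

*An encounter.* On $E_m$ put

$$s=\frac{|W_m|(t-t_m)}\varepsilon\in[-L,L],\qquad\zeta=\bar e_m\Big(Y+\frac{c(t_m)-Z_m(t_m)}\varepsilon\Big)-s.$$

Then $(c+\varepsilon Y-Z_m)/(\varepsilon e_m)=\zeta+O(L\kappa/V)$. By (3.11), $\zeta$ solves (4.5) with a perturbation allowed in Lemma 6.

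Recall that $e_m=1+O(\beta)$. Suppose the entering value satisfies $|Y|\le\frac12\sqrt\Lambda$ and $|\eta_m+Y_2|\ge1/(2M)$. Then the encounter acts as

$$Y\mapsto Y+\big(D(\eta_m+Y_2),0\big)+O(\Lambda^{-5})\quad\text{in }C^1. \tag{4.9}$$

Indeed, the error is $O(M^C/L+\beta\Lambda M^2)$. During the encounter $Y$ moves by $O(\log M)$.

*Composition.* Induct over the encounters, using (4.2) and (4.7)–(4.9). At all times of $\mathcal O$ we obtain

$$|Y|\lesssim M^2,\qquad|Y_2-Y_2^0|\lesssim M^3/\Lambda.$$

These bounds keep the hypotheses of (4.9) valid, since $\Lambda=M^{20}$. They also give $|F(x')-x'|\lesssim\kappa\beta^2$, which is much less than $\beta$.

The derivative $DF(x')$ is a product of factors of two kinds. Each encounter gives a factor close to the shear matrix with entry $D'(\eta_m+Y_2^0)$. Each interval of $\mathcal O$ gives a factor close to the identity. The sum of the errors in all factors is

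$$\lesssim\frac M\Lambda+\frac{\#\mathcal N}{\Lambda^5}+M^3\cdot\frac{M^3}\Lambda\lesssim\frac{M^6}\Lambda.$$

Every partial product of the exact shears has norm $O(M^2)$, because their entries add. Expanding the product gives a total error $O(M^4\cdot M^6/\Lambda)=O(M^{-10})$. ∎

### 4.4 Proof of Proposition 4

Let $x$ be typical. Remove from $[-g,g]$ all $\sigma$ within $2/M$ of some $-\eta_m$. By (4.2), this removes length $O(\lambda^3/M)$ and leaves at most $\lambda^3+1$ intervals.

On each interval $S'\gtrsim g^{-2}$. Indeed, every term of $S'$ is nonnegative, and some $m$ has $|\eta_m+\sigma|\le2g$. Hence $|S(\sigma)|\ge\lambda$ outside a set of total length

$$\lesssim\lambda^3(M^{-1}+\lambda g^2)\lesssim g/\lambda.$$

For each remaining $\sigma$, the point $x+\mathrm i\varepsilon\sigma$ is regular. This follows from Lemma 7, together with the bounds $|S|\lesssim M^2$ and $|S'|\lesssim M^3$ near $\sigma$.

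Let $\mathcal B$ be the set of non-regular points in $B(0,0.4)$. By Fubini and Lemma 5,

$$|\mathcal B|=\frac1{2g}\int_Q\int_{-g}^g1_{\mathcal B}(x+\mathrm i\varepsilon\sigma)\,d\sigma\,dx\lesssim\frac1\lambda.\qquad∎$$

## 5. Dissipation

We return to the original coordinates and prove (2.3). Let $j_*=nJ$, and let $t_*$ be the end of window $j_*$. Note that $t_*+\nu^3<1$.

Let $\tilde\theta$ solve (1.1) with $\tilde\theta(\nu)=\theta_0$. The energy estimate for $\theta-\theta_0$ on $[0,\nu]$, followed by $L^2$ contraction, gives

$$\|\theta(t)-\tilde\theta(t)\|_2\le\|\theta(\nu)-\theta_0\|_2\lesssim\nu k_0^2\le\nu^{1/2}\qquad(t\ge\nu). \tag{5.1}$$

Let $\mathcal X$ be the random flow map of (3.2) from time $\nu$ to time $t_*$. It preserves area, so

$$\tilde\theta(t_*)=\mathbb E\,f,\qquad f=\theta_0\circ\mathcal X^{-1}.$$

We claim that for every tame noise,

$$\|e^{\nu^4\Delta}f\|_1\lesssim\delta_*. \tag{5.2}$$

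**Good particles.** Let $\mathcal G$ be the set of $x\in\overline{B(0,1/4)}$ whose position $x_j$ at the start of window $j$ is regular for every $j\le j_*$. This set is compact.

By Corollary 3 and (4.1), each $x_j$ lies in $B(0,0.3)$, up to and including the first non-regular one. Proposition 4 and area preservation give

$$|B(0,1/4)\setminus\mathcal G|\lesssim\delta_*. \tag{5.3}$$

**Oscillation near a good particle.** Fix $x\in\mathcal G$, and let $S_j$ be the shear at $x_j$ in (4.1). Put

$$c_j=-S_j\,\mathbf e_j^\perp\cdot\mathbf e_{j+1},\qquad P_j=\prod_{i=j}^{j_*}c_i,\qquad\ell=\frac{2\pi}{k_0|P_1|}.$$

Consecutive directions are nearly perpendicular, so $|c_j|\ge\lambda_{(j)}/2$. By the choice of $J$, the product of $|c_j|^{-1}$ over a complete block $q$ is at most $\lambda_q^{-J/2}\le\varepsilon_{q+1}^5$. Together with $k_0=\varepsilon_1^{-4}$, this yields

$$\ell|P_j|\lesssim\varepsilon_{(j)}^4\quad(j\le j_*),\qquad\ell\le\nu^3. \tag{5.4}$$

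Pull back the segment $\sigma\mapsto\mathcal X(x)+\sigma\mathbf e_{j_*+1}$, $0\le\sigma\le\ell$, by the flow. Consider first those $\sigma$ for which the preimage at the start of each window $j$ lies in $B(x_j,\varepsilon_{(j)}^2)$.

Across window $j$, the inverse derivative is $-S_j\,\mathbf e_j\otimes\mathbf e_j^\perp+O(1)$, because $\det DF=1$. For small $h$, it sends a vector $\mathbf e_{j+1}+O(h)$ to

$$c_j\,(1+O(h))\,\big(\mathbf e_j+O(1/\lambda_{(j)})\big).$$

Across a time gap of length $t$ outside the windows, the inverse derivative is $\mathrm{Id}+O(\varepsilon_1^{0.4}t)$.

The directional error is thus reset at each window, and the scalar errors sum to $O(\delta_*)$. So the tangent of the preimage at the start of window $j$ is $P_j(\mathbf e_j+O(\delta_*))$.

By (5.4) and continuity in $\sigma$, the preimages never leave the discs $B(x_j,\varepsilon_{(j)}^2)$. Hence the tangent at time $\nu$ is $P_1(\mathbf e_1+O(\delta_*))$ for all $\sigma\in[0,\ell]$. Along the segment, therefore,

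$$f=\chi(x)\sin\big(k_0\mathbf e_1\cdot x\pm2\pi\sigma/\ell\big)+O(\delta_*).$$

The integral of $f$ over the segment is thus $O(\delta_*\ell)$.

**Covering.** Fix a line parallel to $\mathbf e_{j_*+1}$. Start a segment of the above kind at the first point of $\mathcal X(\mathcal G)$ on the line. Start the next at the first point of $\mathcal X(\mathcal G)$ at or after the end of that segment, and continue.

The lengths are bounded below, since $|S_j|\le M_{(j)}^3$. So we obtain finitely many segments $I\subset B(0,1)$, with disjoint interiors, that cover the part of $\mathcal X(\mathcal G)$ on the line.

Let $\mathfrak g$ be the one-dimensional heat kernel at time $\nu^4$, so that $\|\mathfrak g'\|_1\lesssim\nu^{-2}$. On the line,

$$\|\mathfrak g*(f1_I)\|_1\le\Big|\int_If\Big|+C\frac{|I|^2}{\nu^2}\lesssim(\delta_*+\nu)|I|.$$

Off these segments, $|f|$ is bounded by the indicator of $\mathcal X(B(0,1/4)\setminus\mathcal G)$. Sum over $I$, integrate over the parallel lines, and use (5.3). Convolution in the transverse direction contracts $L^1$, so (5.2) follows.

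**Conclusion.** Noises that are not tame have probability $O(\nu^\infty)$, and $\|f\|_1\le1$ always. Since $|\tilde\theta|\le1$, (5.2) gives

$$\|e^{\nu^4\Delta}\tilde\theta(t_*)\|_2^2\lesssim\delta_*.$$

By Duhamel's formula and (3.1),

$$\|\tilde\theta(t_*+\nu^3)-e^{\nu^4\Delta}\tilde\theta(t_*)\|_2\lesssim\int_0^{\nu^3}(\nu s)^{-1/2}\nu^{-1/2}\,ds\lesssim\nu^{1/2}.$$

The $L^2$ norm of $\tilde\theta$ is nonincreasing. With (5.1) and $\nu\le\delta_*$, we get $\|\theta(1)\|_2^2\lesssim\delta_*$, uniformly in $n$ and in the truncation. This is (2.3), and the theorem is proved. ∎
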